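\documentclass[12pt,reqno]{amsart}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\MM}{{\mathbb M}}
\newcommand{\VV}{{\mathbb V}}
\newcommand{\WW}{{\mathbb W}}
\newcommand{\OOO}{{\mathcal O}}
\newcommand{\KKK}{{\mathcal K}}
\newcommand{\NNN}{{\mathcal N}}
\newcommand{\RRR}{{\mathcal R}}
\newcommand{\WWW}{{\mathcal W}}
\newcommand{\IC}{\operatorname{IC}}
\newcommand{\IH}{\operatorname{IH}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Sing}{\operatorname{Sing}}
\renewcommand{\phi}{\varphi}

\title[Symplectic fourfolds via Prymians of Weyl covers]
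{Lagrangian fibrations of symplectic fourfolds via Prymians of Weyl covers of the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every Lagrangian fibration of a symplectic fourfold over $\PP^2$ with Zariski dense
monodromy is isogenous to the relative Prymian of a Galois cover of the dual plane.
The covers that occur are characterized by two numerical conditions.
Under a genericity hypothesis on the cover, and for $b_2\geq 7$, they fall into six types,
labelled by the root systems $A_1$, $B_2$, $D_4$, $G_2$, $E_6$, $A_5$.
Four types are the known Jacobian and Prym systems.
Fibrations with the two exceptional groups are constructed. Their total spaces are
irreducible symplectic varieties with $b_2=10$ and $b_2=8$, and their fibers have
polarizations of types $(1,3)$ and $(1,1)$.
\end{abstract}

\maketitle

\setcounter{section}{-1}

\section{Introduction}

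Only two deformation classes of smooth irreducible symplectic fourfolds are known, and both
go back to Fujiki \cite{F} and Beauville \cite{Beau-1}. There are more examples once
singularities are admitted. Fujiki obtained symplectic $V$-manifolds by partially resolving
finite quotients, and his list was much enlarged in \cite{Me} and \cite{BGMM}.

Markushevich and Tikhomirov \cite{MT} proposed to start from a Lagrangian fibration instead.
They took a K3 double cover of a Del Pezzo surface of degree 2 and compactified the Prym
surfaces of the curves lying over the lines of the plane. The construction was carried over
to Enriques surfaces in \cite{ASF} and to other antisymplectic involutions in \cite{BCGPSV}.
In dimension four, the systems of \cite{MT} and \cite{ASF} join those of Beauville--Mukai
\cite{Beau-2} and Debarre \cite{D}. All four come from a net of curves on a K3 or abelian
surface. One would like to know how general this method is, and which fibrations it misses.

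We show that the method becomes universal when the involution is replaced by a finite group.
To a $G$-cover $Y$ of the plane and a representation $W$ of $G$ one attaches a vector bundle
$\KKK$ of equivariant $W$-valued 2-forms. If $h^0(\KKK)=1$ and $h^0(\KKK(1))=3$, the Prym
varieties of the curves lying over the lines compactify to a Lagrangian fibration of an
irreducible symplectic fourfold (Theorem \ref{construction}). Conversely, every Lagrangian
fibration over $\PP^2$ with Zariski dense monodromy is obtained, up to isogeny, from a unique
such cover (Theorem \ref{converse}).

We then classify the generic covers, which we call Weyl covers. For them $Y$ is smooth,
$G$ is a Weyl group, and the stabilizers are generated by reflections
(Definition \ref{weyl}). The main point is that the branch curve, if it has degree $D$, has
exactly $D(D-6)/2$ singular points. This leads to a Noether-type formula for $b_2$, and for
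$b_2\geq7$ to the following list (Theorem \ref{classification}).
\begin{center}
\smallskip
\begin{tabular}{c|c|c|c|l}
$G$ & $D$ & $(n_2,n_3,n_4,n_6)$ & $b_2$ & fibration\\ \hline
$A_1$ & $6$ & $(0,0,0,0)$ & $23$ & Beauville--Mukai\\
$B_2$ & $4+4$ & $(0,0,8,0)$ & $16$ & Markushevich--Tikhomirov\\
$D_4$ & $12$ & $(0,36,0,0)$ & $14$ & Arbarello--Sacc\`a--Ferretti\\
$G_2$ & $4+4$ & $(1,2,0,5)$ & $10$ & Theorem \ref{G2}\\
$E_6$ & $16$ & $(20,60,0,0)$ & $8$ & Theorem \ref{E6}\\
$A_5$ & $18$ & $(36,72,0,0)$ & $7$ & Debarre
\end{tabular}
\smallskip
\end{center}
Here $n_m$ counts the singular points of type $v^2=u^m$ on the branch curve, and $b_2$ is the
second Betti number of a model in which the preimage of every irreducible curve is irreducible.
We give equations for all the covers of type $G_2$. From one of their degenerations we obtain
a fibration with group $E_6$, branch curve of degree 16 and $b_2=8$. Neither fibration is
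isogenous to a Jacobian or double-cover Prym system (Remark \ref{notclassical}).

The closest earlier work is that of Fu, Wang and Zheng \cite{FWZ}; see also the report \cite{JS}.
For smooth manifolds of dimension at least 12, they observe that the Radon transform of a
Lagrangian fibration has finite monodromy. They use the resulting root systems to bound
$b_2$ in dimension at least 20. The proof of Theorem \ref{converse} is their argument, adapted to
singular fourfolds. Prym varieties of Weyl group covers of a curve are due to Kanev \cite{Ka}
and Donagi \cite{Do}. The idea of compactifying by the minimal model program is taken from
Sacc\`a \cite{Sa} and Liu--Liu--Xu \cite{LLX}.

The classification is not unconditional: it leaves out nongeneric covers and the range
$b_2\leq6$. We do not prove that the $E_6$-cover of Theorem \ref{E6} is smooth. Nor do we
decide whether the total spaces of the two new fibrations are deformations of known
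$V$-manifolds.

\section{Definition and basic properties of symplectic covers}

We work over $\CC$. Let $\Pi$ be a projective plane, $P$ the dual plane, and
$\ell_t\subset\Pi$ the line represented by $t\in P$. Local systems are rational and defined
on a dense open set. Intersection complexes are normalized to start in degree 0. For a complex
on one of the two planes, $\RRR$ denotes its pullback to the incidence variety followed by the
direct image to the other plane.

\begin{lemma}\label{radon}
Let $\MM$ be a nonconstant absolutely irreducible local system on $\Pi$ or $P$ which underlies
a polarizable variation of Hodge structure. Then
$$\RRR\IC(\MM)\simeq \IH^1(\MM)[-1]\oplus\NNN[-3],$$
where the first summand is constant and $\NNN$ is a nonconstant absolutely simple perverse sheaf.
Up to a shift, $\IC(\MM)$ is the only nonconstant summand of $\RRR\NNN$.

If $\NNN=\IC(\MM')[2]$ has full support, then $\IH^2(\MM)\simeq\IH^1(\MM')$. Moreover,
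$H^0(\ell,\IC(\MM))=H^2(\ell,\IC(\MM))=0$ for all but finitely many lines $\ell$.
\end{lemma}

\begin{proof}
By Brylinski \cite{Br}, $\RRR$ induces an involutive equivalence on perverse sheaves modulo
constant ones. The decomposition theorem therefore gives $\NNN$ and some constant summands.
The latter lie in degree 1, since $\MM$ has no invariants on a general line. The incidence
variety is a $\PP^1$-bundle over each plane, so $\RRR\IC(\MM)$ has cohomology $\IH^1(\MM)$ and
$\IH^2(\MM)$ in degrees 1 and 2. This identifies the constant summand and $\IH^1(\MM')$.
The last assertion is the support condition for $\IC(\MM')$.
\end{proof}

By a {\em cover} we mean a connected normal Galois cover $\pi:Y\to\Pi$ with group $G\neq1$,
together with a faithful absolutely irreducible rational representation $W$ of $G$.
Let $r=\dim W$, and fix an invariant scalar product $(\ ,\ )$ on $W$. Denote by $B$ the branch
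curve and by $\WW$ the local system defined by $W$. Let $\pi':Y'\to\Pi$ be an equivariant
resolution, and let $C_t\subset Y'$ be the pullback of $\ell_t$. Set
$$\KKK=(\pi'_*K_{Y'}\otimes W)^G,\qquad q=h^1(\KKK),\qquad b=\dim\IH^2(\WW).$$
Then $\dim\IH^1(\WW)=2q$ and $\IH^2(\WW)^{2,0}=H^0(\KKK)$. For every $t$, the
Kawamata--Viehweg theorem gives an exact sequence
\begin{equation}\label{res}
0\to H^0(\KKK)\to H^0(\KKK(1))\to (H^0(\omega_{C_t})\otimes W)^G\to H^1(\KKK)\to0 .
\end{equation}
The restrictions of the equivariant 1-forms on $Y'$ map isomorphically onto the last term,
because this map is the cup product with the nef and big class of $C_t$.
Hence the nonconstant part $\VV$ of $H^1(\ell_t,\IC(\WW))=(H^1(C_t)\otimes W)^G$ has rank
$2h^0(\KKK(1))-2h^0(\KKK)$.

\begin{definition}
A cover is {\em symplectic} if $h^0(\KKK)=1$ and $h^0(\KKK(1))=3$. We then denote by $\sigma$ a
generator of $H^0(\KKK)$. For a monodromy invariant lattice $\Lambda\subset\VV$, the family of
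abelian surfaces $A_t$ with first homology $\Lambda_t$ is a {\em relative Prymian} of the cover.
\end{definition}

For a symplectic cover, $H^0(\KKK(1))=\sigma\cdot H^0(\OOO_\Pi(1))$. Let $g_p$ be the local
monodromies of $\WW$ on a general line $\ell$. Computing the Euler characteristic on $\ell$, we get
\begin{equation}\label{degree}
\sum_{p\in\ell\cap B}\rk(g_p-1)=2r+4+2q .
\end{equation}
For $0\neq w\in W$, the 2-form $\sigma_w=(\sigma,w)$ is nonzero, since $W$ is irreducible.
It descends to a resolution $S$ of $Y/G_w$. So, if $H$ is the pullback of a line, then
\begin{equation}\label{KH}
K_S\cdot H\geq0 .
\end{equation}

\section{The relative compactified Prymian of a cover}

A {\em symplectic fourfold} will mean a projective $\QQ$-factorial terminal fourfold with a
symplectic form on its smooth locus. Its singularities are isolated \cite{Na}, and its
Lagrangian fibrations over $P$ are equidimensional \cite[Prop. 114]{dCKS}.

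\begin{lemma}\label{betti}
Let $f:X\to P$ be a Lagrangian fibration of a symplectic fourfold, and assume that the local
system $\VV$ of the groups $H^1(X_t,\QQ)$ is absolutely irreducible. Then $H^1(X,\QQ)=0$ and
$$H^2(X,\QQ)\simeq\IH^1(\VV)\oplus\QQ(-1)^{2+v}.$$
Here $v=\sum_\Gamma(v_\Gamma-1)$, where $v_\Gamma$ is the number of irreducible components of the
preimage of an irreducible curve $\Gamma\subset P$.
\end{lemma}

\begin{proof}
Apply the decomposition theorem to a resolution of $X$. The local system $\VV$ has no invariants,
and those of $\bigwedge^2\VV$ are spanned by the polarization. So $H^1=0$, and $H^2$ is the sum
of $\IH^1(\VV)$, a polarization and the classes of vertical divisors. As $X$ is $\QQ$-factorial with
rational singularities, $H^2(X,\QQ)$ is a complement to the exceptional classes.
\end{proof}

\begin{theorem}\label{construction}
Every relative Prymian of a symplectic cover is birational over $P$ to a Lagrangian fibration
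$f:X\to P$ of a symplectic fourfold. The variety $X$ is irreducible symplectic in the sense
of \cite{HP}, and $b_2(X)=b+2+v$.
\end{theorem}

\begin{proof}
Let $(e_i)$ be a basis of a $G$-invariant lattice $L\subset W$. Up to isogeny, $A_t$ is the kernel of
$(J(C_t)\otimes L)^G\to\operatorname{Alb}(Y')\otimes L$. So there is a homomorphism
$a\mapsto\sum z_i(a)\otimes e_i$ from $A_t$ to $J(C_t)\otimes L$ with finite kernel.
Regard $z_i(a)$ as a class of 0-cycles on $Y'$. By \cite{Mum}, this family of cycles transforms
$\sigma_{e_i}$ into a holomorphic 2-form on any smooth projective model $X'$ of the total space.
Let $\Omega$ be the sum of these forms.

The construction is additive in the cycles, and $\Omega$ vanishes on the fibers and on the zero
section. Hence $\Omega^2$ is invariant under translations. Along the zero section, $\Omega$ is
the pairing of $T_tP$ with $\operatorname{Lie}A_t$ given by
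$$T_tP=H^0(\OOO_{\ell_t}(1))\longrightarrow (H^0(\omega_{C_t})\otimes W)^G,\qquad
\xi\mapsto\operatorname{Res}(\xi\sigma/\ell_t).$$
The dual of $\operatorname{Lie}A_t$ is the quotient of the target by the 1-forms coming from $Y'$.
By (\ref{res}) it equals $\sigma\cdot H^0(\OOO_{\ell_t}(1))$, so the pairing is perfect.

The same holds at the generic point of any curve $\Gamma\subset P$. Indeed, the total space of the
family $(C_t)$ is a $\PP^1$-bundle over $Y'$, hence smooth, and the generic curve over $\Gamma$
has a reduced component. By Raynaud's theorem \cite[9.5/4]{BLR}, the N\'eron model of the Jacobian
has Lie algebra $H^1(\OOO_{C_t})$. Isogenies induce isomorphisms on the Lie algebras of N\'eron
models in characteristic 0. So the formula above persists by continuity, and $\Omega$ is
nondegenerate on the identity component of the N\'eron model of $A$.

Choose $X'\to P$ so that all these components appear as divisors. The effective canonical divisor
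$Z=\operatorname{div}\Omega^2$ is vertical, and over each $\Gamma$ there is a prime divisor
dominating $\Gamma$ which is not in $Z$. By \cite[Theorem 1.8]{Bi}, a minimal model program over
$P$ then terminates and contracts $Z$. On the resulting $\QQ$-factorial terminal variety $X$,
the form $\Omega$ is symplectic.

Lemmas \ref{radon} and \ref{betti} give $b_2(X)$, as well as $h^{1,0}=0$ and $h^{2,0}=1$.
Let $X_1\to X$ be a connected finite cover, \'etale in codimension 1. Since $f$ has a section
outside a finite set, $X_1\to P$ has connected fibers, and they are isogenous to those of $f$.
So $h^{1,0}=0$ and $h^{2,0}=1$ for $X_1$ too. By the decomposition theorem of \cite{HP}, $X$ is
irreducible symplectic.
\end{proof}

We call $X$ a {\em compactified Prymian}. Its general singular fibers can be read off from $\Lambda$.
Outside codimension 2 in $P$, the smooth locus of $f$ is the N\'eron model \cite{Kim}.
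Say that the local monodromy $T$ along $\Gamma$ is of type $I_k$ if $T$ is unipotent and
$(T-1)\Lambda=k\ZZ\delta$ with $\delta$ primitive. Then the general fiber over $\Gamma$ is a
reduced cycle of $k$ elliptic ruled surfaces with normal crossings \cite{HO}. Its components are
indexed by $\ZZ\delta/k\ZZ\delta$.

\begin{theorem}\label{converse}
Let $f:X\to P$ be a Lagrangian fibration of a symplectic fourfold whose monodromy is Zariski
dense in $Sp_4$. Then the Albanese variety of its generic fiber is isogenous to the relative
Prymian of a unique symplectic cover of $\Pi$.
\end{theorem}

\begin{proof}
We follow \cite[Prop. 2.6 and Lemma 2.7]{FWZ}. Outside a finite set,
$R^if_*\OOO_X\simeq\Omega^i_P$ by \cite{Mat}, \cite{Sch}. Apply Lemma \ref{radon} to the local
system $\VV$ of $f$.

The sheaf $\NNN$ is not supported at a point, since $\VV$ has full support. Suppose that it is
supported on a curve $Z$. Then, up to a constant summand, $\VV_t=\bigoplus_{z\in Z\cap\ell_t}\NNN_z$,
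and the monodromy permutes the summands transitively. Zariski density forces $Z$ to be a line.
But then $\VV$ is pulled back from $\PP^1$ by a projection. The same is true of $R^1f_*\OOO_X$
outside a finite set, as this sheaf is determined by the variation of Hodge structure \cite{Ko}.
This is impossible, because $\Omega^1_P$ does not split.

Thus $\NNN=\IC(\WW)[2]$ for some $\WW$, and $H^1(m,\IC(\VV))=\IH^1(\VV)\oplus\WW_m$ for a general line
$m\subset P$. This space is a summand of $H^2$ of the smooth threefold $X_m=f^{-1}(m)$, and
$$h^2(\OOO_{X_m})=h^1(\Omega^1_P|_m)+h^0(\Omega^2_P|_m)=1 .$$
By Lemma \ref{betti}, the symplectic form lies in $\IH^1(\VV)$. So $\WW$ is of type $(1,1)$.
It preserves a lattice and a definite form, hence has finite monodromy, and this defines a cover.

Now use Lemma \ref{radon} for $\WW$. We get $h^0(\KKK)=h^{2,0}(\IH^1(\VV))=1$, and $\VV$ is the
nonconstant part of $H^1(\ell_t,\IC(\WW))$. As $\VV$ has rank 4, $h^0(\KKK(1))=3$. An isomorphism
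of absolutely irreducible local systems underlying variations of weight 1 respects the Hodge
structures, and so gives the isogeny. Finally, $\VV$ determines $\WW$.
\end{proof}

\section{Local structure of a Weyl cover}

\begin{definition}\label{weyl}
A {\em Weyl cover} is a symplectic cover such that:

(a) $Y$ is smooth;

(b) every stabilizer $G_y$ is generated by at most two reflections of $W$;

(c) no component of $B$ is a line, a conic or a three-cuspidal quartic.
\end{definition}

The stabilizers generate $G$, so $G$ is an irreducible Weyl group. By (\ref{degree}), the degree
of $B$ is
$$D=2r+4+2q .$$
Over a singular point of $B$ the stabilizer is dihedral of order $2m$, with $m\in\{2,3,4,6\}$.
It acts in the standard way in some local coordinates $x,y$ on $Y$. The functions $u=xy$ and
$v=x^m+y^m$ are coordinates on $\Pi$, and $B$ is given by $v^2=4u^m$. Let $n_m$ be the number of
such points.

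The bundle $\WWW=(\pi_*\OOO_Y\otimes W)^G$ satisfies $\KKK=\WWW^\vee\otimes K_\Pi$. Near a point $p\in B$
it has a basis formed by vectors fixed by the stabilizer and by the following sections.

(i) If the stabilizer is abelian, there is one section $\phi=x\alpha$ for each branch of $B$.
Here $\alpha$ is the root of the branch, and $x^2$ is its local equation.

(ii) If $m\geq3$, there are two sections $\phi_0=(x,y)$ and $\phi=(y^{m-1},x^{m-1})$. They are
written in isotropic coordinates on the plane spanned by the roots of the stabilizer.

Let $\omega$ be a local generator of $K_\Pi$. Set $c=(\sigma,\phi)/\omega$ and
$c_0=(\sigma,\phi_0)/\omega$. These are holomorphic functions near $p$.

\begin{lemma}\label{nonvanishing}
For every branch of $B$ at every point $p$, we have $c(p)\neq0$.
\end{lemma}

\begin{proof}
Let $\ell$ be the tangent line to the branch, $z$ a coordinate on $\ell$ at $p$, and
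$C=\pi^{-1}(\ell)$. The curve $C$ is reduced and connected.

The function $\phi/z$ is bounded on $C$ over $p$. In case (i), $x^2$ vanishes on $\ell$ to some order
$k\geq2$. In case (ii), we can take $z=u$, and $v=O(u^2)$ on $\ell$. So $x$ and $y$ are
$O(|u|^{\min(1/2,\,2/m)})$. We also see that $\phi/z$ tends to 0, unless $k=2$ or $m=3$.

The obstruction to finding a meromorphic section of $\WWW|_\ell$ with polar part $\phi/z$ is the
functional $\theta\mapsto\operatorname{res}_p(\theta,\phi/z)$ on $(H^0(\omega_C)\otimes W)^G$.
It vanishes on the 1-forms coming from $Y$, because $\phi/z$ is bounded. Suppose that $c(p)=0$.
Then it also vanishes on $\sigma\cdot H^0(\OOO(1))$, and hence is zero by (\ref{res}).
We obtain a nonzero equivariant $W$-valued function $g$ on $C$, which is bounded and is regular
away from $\pi^{-1}(p)$. It is constant on each irreducible component of $C$.

If $\phi/z$ tends to 0, then $g$ is continuous, hence constant. This contradicts $W^G=0$.

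Let now $k=2$ or $m=3$. View $g$ as a flat section of $\WW$ on $\ell\setminus B$. Near any other
point of $\ell\cap B$ its value is fixed by the whole stabilizer, so it extends to the neighboring
lines. Let $\ell'$ be a general tangent to the same branch, close to $\ell$. In a small disc about
$p$, it meets $B$ at the point of contact, around which the monodromy is trivial, and in at most
one more point. So $g$ extends from the boundary of the disc to a nonzero flat section on
$\ell'\setminus B$. By duality, $H^2(\ell',\IC(\WW))\neq0$. The branch is not a line, so this holds
for infinitely many $\ell'$, contrary to Lemma \ref{radon}.
\end{proof}

\begin{proposition}\label{numerics}
For a Weyl cover, $B$ has exactly $D(D-6)/2$ singular points, and
\begin{gather}
2n_3+3n_4+4n_6=24(r+q-1),\label{chi}\\
b+2=26-3r-2q-\tfrac12n_4-2n_6 .\label{noether}
\end{gather}
Suppose that $G$ has two classes of reflections. Write $B=B_1\cup B_2$ accordingly, and let $B_i$ have
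degree $D_i$ and $N_i$ singular points. Then $D_i$ is even, $D_i\geq4$, and
\begin{equation}\label{Ni}
2N_i=D_i(D_i-6)+n_4+2n_6 .
\end{equation}
\end{proposition}

\begin{proof}
The square $(\sigma,\sigma)$ is a section of $2K_\Pi+B$, that is, a form $F$ of degree $D-6$.
By Lemma \ref{nonvanishing}, $F$ does not vanish at the smooth points of $B$. At a node with branches
$u_1=0$ and $u_2=0$, its linear part is $a_1u_1+a_2u_2$ with $a_1a_2\neq0$. In case (ii), the basis
dual to $\phi,\phi_0$ is $(x,-y)/(x^m-y^m)$, $(-y^{m-1},x^{m-1})/(x^m-y^m)$. So, up to a unit and
modulo the equation of $B$,
$$F=c^2u-cc_0v+c_0^2u^{m-1}.$$
Thus, at a singular point of $B$, the order of $F$ on each branch is the multiplicity of that
branch. For any union $B'$ of components of $B$, B\'ezout's theorem gives
\begin{equation}\label{bezout}
(D-6)\deg B'=\sum_{p\in\Sing B}\operatorname{mult}_pB' .
\end{equation}
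Taking $B'=B$, we find the number $N=D(D-6)/2$ of singular points.

Let $L(g)$ be the holomorphic Lefschetz number of $g$ on $Y$. As $\chi(\OOO_\Pi)=1$,
$$\chi(\WWW)-r=\frac1{|G|}\sum_{g\in G}(\operatorname{tr}_Wg-r)L(g).$$
A reflection with fixed curve $R_g$ contributes $K_Y\cdot R_g/2$ to the sum. Each nontrivial rotation in
a stabilizer contributes $-1$ at that point. Since $\sum R_g=\frac12\pi^*B$ and
$K_Y=\pi^*(K_\Pi+\frac12B)$, we obtain
\begin{equation}\label{lefschetz}
\chi(\KKK)=\chi(\WWW)=r+\frac{D(D-6)}8-\sum_m\frac{m-1}{2m}\,n_m .
\end{equation}
This formula uses only (a) and (b). Substituting $\chi(\KKK)=1-q$ and $D(D-6)=2N$ gives (\ref{chi}).

The topological Euler characteristic of $\IC(\WW)$ is
$$b-4q=3r-e(B)-N,\qquad\text{where}\quad e(B)=3D-D^2+\sum(m-1)n_m .$$
So $b-4q=3r+3D-\sum(m-2)n_m$, and (\ref{noether}) follows from (\ref{chi}).

Each $B_i$ is nonempty and is the branch curve of an intermediate double cover. So $D_i$ is even, and
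$D_i\geq4$ by (c). The curves $B_1$, $B_2$ meet at the points with $m=4,6$ and at some number
$\lambda$ of nodes. Thus $D_1D_2=\lambda+2n_4+3n_6$, while (\ref{bezout}) gives
$D_i(D-6)=2N_i+\lambda+n_4+n_6$. Subtracting, we get (\ref{Ni}).
\end{proof}

\section{Classification of Weyl covers}

For the classical root systems we use an intermediate surface. In types $B_r$ and $D_r$, let $w=e_1$ be
the first coordinate vector. In type $A_r$, let $w$ be the projection of $e_1\in\QQ^{r+1}$ to $W$.
The groups $G_y\cap G_w$ are generated by reflections, so $S=Y/G_w$ is smooth. Set $k=K_S\cdot H$.

In types $B_r$ and $D_r$, the change of sign of $w$ induces an involution $\tau$ of $S$. The
anti-invariant part of $H^*(S)$ is $(H^*(Y)\otimes W)^G$. Let $\nu$ be the number of nodes of $B$
whose roots are of the form $e_i-e_j$, $e_i+e_j$. Let $B_2$ be the part of $B$ with roots $e_i$, and put
$D_2=0$ in type $D_r$. The Hurwitz formula gives
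\begin{equation}\label{k}
k=2D-D_2-6r=8+4q-2r-D_2 .
\end{equation}

\begin{lemma}\label{surface}
In type $A_r$, we have $K_S=0$. In types $B_r$ and $D_r$, the number $\nu$ is divisible by $4$, and
$$3k\leq2\nu\leq3k+\frac{k^2}{2r}.$$
\end{lemma}

\begin{proof}
Let $K$ be the divisor of $\sigma_w$ on $S$, and $R\sim K+3H$ the ramification curve of $S\to\Pi$.
Suppose that $y\in Y$ lies over $R$, so that $G_y$ does not fix $w$. If $G_y$ has order 2, or if one of its
reflections fixes $w$, then Lemma \ref{nonvanishing} shows that $\sigma_w$ generates $K_S$ at the image of $y$.
For example, in case (ii) we may assume that the reflection exchanges $x$ and $y$. Then $\sigma_w$ is a
unit times $(x-y)\,dx\wedge dy$.

Going through the pairs of roots, one finds only one other possibility: the roots of $G_y$ are
$e_1\pm e_j$. This gives $\nu$ points of $S$, and none in type $A_r$. At each of them $R$ has a node, and $K$
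is smooth and transversal to both branches. These points are exactly the isolated fixed points of $\tau$. So
$$K^2+3k=K\cdot R=2\nu .$$

Suppose that $E$ is a $(-1)$-curve. It lies in $K$, and $E\cdot R\geq2$, so it passes through one of
the $\nu$ points. As $p_g(S)>0$, distinct $(-1)$-curves are disjoint, whence $\tau E=E$. The normal
bundle of $E$ has odd degree, so the second fixed point of $\tau$ on $E$ lies on a fixed curve.
But the fixed curves lie in $R$ and miss the $\nu$ points, so they do not meet $K$.

Hence $S$ is minimal and $K^2\geq0$. In type $A_r$ this gives $k=0$, so $K=0$. In the other types
$H^2=2r$, and the Hodge index theorem gives $K^2\leq k^2/2r$. Finally, the holomorphic Lefschetz number of
$\tau$ is $\nu/4$, because $K$ misses the fixed curves.
\end{proof}

\begin{theorem}\label{classification}
A Weyl cover with $b+2\geq7$ is of type $A_1$, $B_2$, $D_4$, $G_2$, $E_6$ or $A_5$. Its branch curve and
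the number $b_2=b+2$ are as in the table of the Introduction. We have $q=2$ for $A_5$, and $q=0$ otherwise.

For $A_1$, the surface $S$ is a K3 surface of degree $2$. For $A_5$, it is a $(1,3)$-polarized abelian
surface. For $B_2$ and $D_4$, it is a K3 surface, and $S/\tau$ is respectively a Del Pezzo surface of
degree $2$ and an Enriques surface of degree $4$. In these four cases the relative Prymian is isogenous to
the system named in the table.
\end{theorem}

\begin{proof}
By (\ref{noether}), the hypothesis reads
\begin{equation}\label{19}
3r+2q+\tfrac12n_4+2n_6\leq19 .
\end{equation}

{\em Type $A_r$.} The surface $S$ is K3 or abelian, of irregularity $q$, and $D=3H^2=3(r+1)$.
Hence $r=1+2q$, and $(r,q)=(1,0)$ or $(5,2)$.

{\em Type $E_r$.} By (\ref{19}), $r=6$ and $q=0$.

{\em Type $G_2$.} No two roots of the same length are orthogonal, so $n_3=N_1+N_2$. Using (\ref{chi}),
(\ref{Ni}) and $D_i\geq4$, we get
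$$12(1+q)-4n_6=\tfrac12(D_1^2+D_2^2-6D)\leq2q^2+2q-8 .$$
By (\ref{19}), $n_6\leq6-q$. So $14q-4\leq2q^2$ with $q\leq6$, and $q=0$. Then $D_1=D_2=4$, $n_6=5$ and
$N_1=N_2=1$.

{\em Type $F_4$.} Killing one class of reflections maps $G$ onto the symmetric group $\mathfrak S_3$.
So $\pi_1(\Pi\setminus B_i)$ is nonabelian. The three-cuspidal quartic is the only irreducible quartic with
nodes and cusps that has this property \cite{Z}. By (c), $D_i\geq6$. Hence
$$12(3+q)-\tfrac32n_4=n_3\leq N_1+N_2\leq n_4+2q^2+6q .$$
By (\ref{19}), $n_4\leq14-4q$. So $1+16q\leq2q^2$ with $q\leq3$, which is impossible.

{\em Types $B_r$, $D_r$ with $k=0$.} Here $S$ is K3 or abelian, and $\tau$ is antisymplectic. If $S$ is
abelian, then $b=4$, which is excluded. So $q=0$ and $D_2=8-2r$. As $D_2\neq2$, the type is $B_2$ or $D_4$.
For $B_2$, we find $n_4=8$ and $N_i=0$, so $S/\tau$ is a double plane branched in a smooth quartic.
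For $D_4$, the involution has no fixed points.

{\em Types $B_r$, $D_r$ with $k>0$.} We show that this case does not occur.

Let $r=2$. Then $D_1D_2=2n_4=16(1+q)$ and $D_1+D_2=8+2q$. So $q(q-8)\geq0$, and (\ref{19}) gives $q=0$.
Then $D_2=4$ and $k=0$.

For $r\geq3$, the number $k$ is even, and by Lemma \ref{surface} the interval $[3k,3k+k^2/2r]$ contains a
multiple of 8. So $k\geq6$, and $k\geq8$ if $r\geq4$.

Let the type be $B_3$. By (\ref{k}) and (\ref{19}), we have $2\leq q\leq5$ and $n_4\leq20-4q$. Also
$4\leq D_1\leq6+2q$. Every node of $B_1$ is counted by $\nu$, so
$$\nu=N_1-n_3=\tfrac12D_1(D_1-6)+2n_4-12(2+q)\leq2q^2-14q+16<0 .$$

Let $r\geq4$. Then $4q\geq2r+D_2$, and (\ref{19}) gives $8r+D_2+n_4\leq38$. So $r=4$, $q\leq3$ and
$D_2\leq4$. If $D_2=4$, then $n_4\geq8$ by (\ref{Ni}), which is too large. Thus the type is $D_4$ and $k=4q$.
By triality there are three choices of the orbit of $w$, and each node of $B$ is counted by $\nu$ for exactly
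one of them. Lemma \ref{surface} gives $n_2\geq18q$, whereas Proposition \ref{numerics} gives
$n_2=2q(q+3)$. This is impossible for $1\leq q\leq3$.

The remaining entries of the table follow from Proposition \ref{numerics}. In the classical cases, $\VV$
is the vanishing cohomology of the curves of the net on $S$, or its $\tau$-anti-invariant part.
This identifies the systems.
\end{proof}

\section{The Prymians of types $G_2$ and $E_6$}

For linear forms $x,y,a,e$ and a quadratic form $c$ on $\Pi$, set
\begin{equation}\label{equations}
F_1=y^2c+3ya^2e+xa^3,\qquad F_2=x^2c-3xae^2-ye^3,\qquad Q=xa+ye .
\end{equation}
Then $x^2F_1-y^2F_2=Q^3$. Let $Y$ be the normalization of the cover given by
\begin{equation}\label{cover}
zw=Q,\qquad z^3=x\sqrt{F_1}+y\sqrt{F_2},\qquad w^3=x\sqrt{F_1}-y\sqrt{F_2}.
\end{equation}
The Weyl group of $G_2$ acts on $(z,w)$ by its reflection representation $W$. Let $B_i=\{F_i=0\}$.

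\begin{proposition}\label{G2cover}
Let $B_2$ be a quartic whose singularities are one or three ordinary cusps. Then it can be written in the
form (\ref{equations}) so that the following assertions hold.

(i) The only singularity of $B_1$ is one cusp. The curves $B_1$, $B_2$ meet transversally at one point and
have contact of order $3$ at five points.

(ii) The cover $Y$ is branched along $B_1\cup B_2$. It satisfies (a) and (b), except over the second and
third cusps of $B_2$. There the stabilizer has order $2$, and $Y$ has rational double points.

(iii) The cover is symplectic, and $q=0$.

Conversely, every Weyl cover of type $G_2$ with $q=0$ is given by (\ref{equations}) and (\ref{cover}).
\end{proposition}

\begin{proof}
(i) Place a cusp $p_0$ of $B_2$ at $x=e=0$, with tangent $x=0$. Then $F_2$ has the required form, and $y,c$
do not vanish at $p_0$. Let $p_1$ be the point $x=y=0$. A substitution $y\mapsto y+\epsilon x$,
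$a\mapsto a-\epsilon e/3$ preserves $F_2$ and makes $a(p_1)\neq0$. Now make the substitution
$$a\mapsto a+\mu x,\qquad c\mapsto c+3\mu e^2$$
with $\mu$ general. It preserves $F_2$ and adds $\mu x^2$ to $Q$.

The conics of this pencil cut on $B_2$ the divisor $2p_0+p_1$ and a base point free pencil of degree 5.
So $Q$ meets $B_2$ transversally in five more points, at which $xy\neq0$. By the identity
$x^2F_1-y^2F_2=Q^3$, the curve $B_1$ is smooth there and has contact of order 3 with $B_2$. At $p_1$ the linear
parts of $F_1,F_2$ are $a^2(xa+3ye)$ and $-e^2(3xa+ye)$, so the intersection is transversal. This accounts for
all of $B_1\cap B_2$.

Where $xyF_2\neq0$, the curves $B_1$ are the level sets of an algebraic function $\mu$, so the general one is
smooth. On $x=0$, they cut $p_1$ and a base point free pencil of degree 3, so they are smooth there too.
On $y=0$ there remains the point $p_2$ given by $y=a=0$. It moves with $\mu$, so $F_2=x^2c\neq0$ at $p_2$.
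Hence it is an ordinary cusp of $B_1$.

(ii) Where $Q\neq0$, the cover is locally obtained by adjoining $\sqrt{F_1}$ and $\sqrt{F_2}$. It is
unramified at the general points of $Q=0$, where one of $z^3,w^3$ is a unit. So the branch curve is
$B_1\cup B_2$, and the two components give the two classes of reflections.

At the five contact points, $zw$ and $z^6+w^6$ are local coordinates on $\Pi$. So $Y$ is smooth there, with
stabilizer $G$; in particular $Y$ is connected. At $p_0$ and $p_2$, the functions $zw$ and $z^3\pm w^3$ are local
coordinates. So $Y$ is smooth, with stabilizer $\mathfrak S_3$. At the node $p_1$, the two local monodromies are
distinct commuting reflections, so $Y$ is smooth again. At the other cusps of $B_2$ we have $Q\neq0$.

(iii) If $B_2$ has one cusp, then (\ref{lefschetz}) gives
$\chi(\KKK)=4-\frac14-\frac23-\frac{25}{12}=1$. By (ii), a cover with three cusps is a flat limit of such covers
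and has only rational double points. So $\chi(\KKK)=1$ for it too. Restricting to a line, we find
$h^0(\KKK(1))=\chi(\KKK(1))=3$. As $h^2(\KKK)=0$, we have $h^0(\KKK)\geq1$. Two independent sections of $\KKK$
would give at least five sections of $\KKK(1)$. So $h^0(\KKK)=1$ and $q=0$.

For the converse, Proposition \ref{numerics} shows that $B$ is as in the table. We have $\chi(\WWW(1))=1$ and
$h^2(\WWW(1))=h^0(\KKK(-1))=0$. Let $(z,w)$ be a nonzero section of $\WWW(1)$. Then $zw=Q$ is a quadratic form.
The semi-invariants $z^3\pm w^3$ are $2x\sqrt{F_1}$ and $2y\sqrt{F_2}$, with nonzero linear forms $x,y$.
Hence $x^2F_1-y^2F_2=Q^3$.

The conic $Q$ passes through the eight singular points of $B$. By B\'ezout, it is smooth and transversal to $B_1$
at the five contact points. Suppose that $x,y$ are proportional. Then $Q=xx'$, and a combination of $F_1$, $F_2$
equals $xx'^3$. So the five points lie on the line $x'=0$, which is absurd. Therefore $x,y$ are independent and
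$Q=xa+ye$. Finally, $x^2(F_1-3ya^2e-xa^3)=y^2(F_2+3xae^2+ye^3)$ gives $c$.
\end{proof}

We next describe the monodromy. Let the roots attached to $B_1$ have square 2 and those attached to $B_2$
square 6. Let $L$ be the root lattice. If $j$ is the inclusion of $\ell_t\setminus B$ in $\ell_t$, put
$\Lambda=H^1(\ell_t,j_*L)$.

The group $G$ has no coinvariants in $L$ or $L^\vee$, and the coinvariants of each reflection are torsion free.
So $\Lambda$ is a lattice, and its dual for the cup product $\langle\ ,\ \rangle$ is
$\Lambda^\vee=H^1(\ell_t,j_*L^\vee)$. On $L^\vee/L=\ZZ/3$, the two classes of reflections act by $1$ and $-1$. Hence
\begin{equation}\label{kernel}
\Lambda^\vee/\Lambda\simeq H^1(E_t,\ZZ/3),
\end{equation}
where $E_t$ is the elliptic double cover of $\ell_t$ branched in $B_2$. So the polarization has type $(1,3)$.

An arc in $\ell_t$ joining two branch points with the same root $\gamma$ defines a vanishing cycle
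$\delta\in\Lambda$. By the Picard--Lefschetz formula, the half twist along this arc acts by
\begin{equation}\label{PL}
\xi\mapsto\xi\pm\frac2{(\gamma,\gamma)}\langle\xi,\delta\rangle\delta .
\end{equation}
Two such arcs meeting only at a common end give $\langle\delta,\delta'\rangle=\pm(\gamma,\gamma)/2$.
If $(\gamma,\gamma)=6$, then $\delta/3\in\Lambda^\vee$. A general line through a point with dihedral stabilizer
has no vanishing cycles, since the two colliding branch points have independent roots.

A quartic with one cusp has 16 flexes, each of multiplicity at most 2. So one of them is not among the six points
of $B_1\cap B_2$. Near the corresponding flex tangent there are two vanishing arcs with a common end.

\begin{theorem}\label{G2}
The Weyl covers of type $G_2$ in Theorem \ref{classification} form one nonempty irreducible family, given by
(\ref{equations}) and (\ref{cover}). The compactified Prymian with lattice $\Lambda$ is a singular irreducible
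symplectic fourfold with $b_2=10$, fibered in $(1,3)$-polarized abelian surfaces.
\end{theorem}

\begin{proof}
The first assertion is Proposition \ref{G2cover}. The monodromy of $\VV$ is trivial except along the dual curves
$\Delta_i=B_i^\vee$. By (\ref{PL}) and the existence of a flex, it is of type $I_1$ along both. So $v=0$ and
$b_2=b+2=10$. A smooth irreducible symplectic fourfold has $b_2\leq8$ or $b_2=23$ by \cite{Gu}.
\end{proof}

Now let $B_2$ have three cusps. Then $\Delta_1$ has degree 9 and $\Delta_2$ is a nodal cubic. The local system
$\VV$ also ramifies along the two lines $m_1,m_2\subset P$ dual to the second and third cusps.

\begin{lemma}\label{special}
In this case there is a principally polarized invariant lattice $\Lambda'\supset\Lambda$. Its monodromy is of type
$I_1$ along $\Delta_1$, $m_1$, $m_2$, and of type $I_3$ along $\Delta_2$. In the compactified Prymian $X_0$, the
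preimage of $\Delta_2$ has three irreducible components $E_1,E_2,E_3$, and $b_2(X_0)=8$.
\end{lemma}

\begin{proof}
Consider lines close to the tangent at the second or third cusp. They meet $B_2$ near the cusp in three points with
the same root, given up to higher order terms by $z^3=(\alpha z+\beta)^2$. Take $\alpha>0$ and let $\beta$ run from 0 to
$-4\alpha^3/27$. The three roots are real. The first two collide at the start, and the last two at the end.

So the vanishing cycles $\delta'$ of $m_i$ and $\delta$ of $\Delta_2$ come from arcs with a common end. With
$\varepsilon=\delta/3$, we have $\langle\varepsilon,\delta'\rangle=\pm1$. Since $\delta'/3\in\Lambda^\vee$, it follows that
$\varepsilon\notin\Lambda$. The braid monodromy along $m_i$ is the cube of a half twist. So the local monodromies along
$\Delta_2$ and $m_i$ are
$$\xi\mapsto\xi\pm3\langle\xi,\varepsilon\rangle\varepsilon,\qquad \xi\mapsto\xi\pm\langle\xi,\delta'\rangle\delta' .$$

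Thus $\Lambda^\vee/\Lambda$ ramifies only along $\Delta_2$. The group $\pi_1(P\setminus\Delta_2)$ is cyclic, generated by a
meridian \cite{Z}. Therefore $\varepsilon$ is fixed modulo $\Lambda$ by the whole monodromy group. The lattice
$\Lambda'=\Lambda+\ZZ\varepsilon$ is invariant, and it is unimodular by (\ref{kernel}). The vectors $\varepsilon$, $\delta'$
are primitive in it. So are the vanishing cycles of $\Delta_1$, because $B_1$ has a flex. This gives the types.

No loop takes $\varepsilon$ to $-\varepsilon$, so the three components of the fibers over $\Delta_2$ are not permuted.
Hence $v=2$. On a general line $m\subset P$ there are $9+3+2=14$ singular fibers, so
$h^1(m,\IC(\VV))=14-8=6$. By Lemma \ref{radon}, this number is $b+r$. So $b=4$ and $b_2(X_0)=8$.
\end{proof}

\begin{theorem}\label{E6}
There is an irreducible symplectic fourfold with $b_2=8$ and Picard number $2$ which has a Lagrangian fibration in
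principally polarized abelian surfaces. The symplectic cover of this fibration has as its group the Weyl group of
$E_6$. It has $q=0$, and it is branched along a curve of degree $16$, with reflections as local monodromies.
\end{theorem}

\begin{proof}
Let $\lambda=f^*\OOO_P(1)$ on $X_0$, and let $h$ be an ample class. By the local Torelli theorem \cite{BL}, a very
general small locally trivial deformation $X$ of $(X_0,\lambda,h)$ has Picard number 2. The sheaf $R^1f_*\OOO_{X_0}$ is
torsion free \cite{Ko} and equals $\Omega^1_P$ outside a finite set. So $H^1(X_0,\lambda)=0$, and the three sections of
$\lambda$ extend. They define a fibration $X\to P$ in principally polarized abelian surfaces. It is Lagrangian, because
$\lambda$ is isotropic for the Beauville--Bogomolov form.

The monodromy of $X_0$ is absolutely irreducible and generated by transvections, hence Zariski dense. That of $X$
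contains it. From now on, $\VV$, $\WW$, $G$, $r$, $q$, $b$ refer to $X$ and to the cover given by Theorem \ref{converse}.
Since $X$ has Picard number 2, we have $v=0$ and $b=6$. For a general line $m\subset P$, the threefold $X_m$ is a smooth
deformation of $X_{0,m}$.

{\em Step 1: the fibers of $X_m\to m$ are irreducible.} Otherwise, a component $Z$ of some fiber specializes to one or
two components of a fiber of type $I_3$. The curve class $Z\cdot h$ is algebraic on $X$ and has degree 0 on $\lambda$.
Its dual for the Beauville--Bogomolov form lies in $\QQ\lambda+\QQ h$ and is orthogonal to $\lambda$. So it is a multiple of
$\lambda$. The vertical classes $E_i$ are orthogonal to $\lambda$, whence $Z\cdot h\cdot E_i=0$. But on $X_0$ this number is
positive if $E_i$ is a component not occurring in the limit of $Z$.

{\em Step 2: $r=6$.} The decomposition theorem gives $b_2(X_{0,m})=2+6+3\cdot2=14$, the last term coming from the three
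reducible fibers. By Step 1, $h^1(m,\IC(\VV))=12$. So $r=12-b=6$.

{\em Step 3: $q=0$.} The kernel of $\IH^3(X)\to H^3(X_m)$ is invariant under locally trivial deformations. The fibers have
dimension 2, so summands supported at points do not contribute to $\IH^3(X)$. By the decomposition and weak Lefschetz theorems,
the kernel is the sum of $\IH^2(\VV)$ and of groups $\IH^1(\Gamma,\mathbb L_\Gamma)$. Here $\mathbb L_\Gamma$ is the local system of
components of the fibers over a curve $\Gamma$, modulo the whole fiber. For $X_0$ all these groups vanish: its cover has
irregularity 0, and the only nonzero $\mathbb L_\Gamma$ is constant on the rational curve $\Delta_2$. Hence
$2q=\dim\IH^2(\VV)=0$. By (\ref{degree}),
\begin{equation}\label{16}
\sum\rk(g_p-1)=16 .
\end{equation}

{\em Step 4: the local monodromies.} Near a double curve of a general singular fiber, the map $X_0\to P$ has the form
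$(s,uv)$, and the Hamiltonian flow of $s$ has no zeros. By the Morse lemma, this form persists on $X$. So the discriminant of
$X$ has one smooth sheet near a general point of $\Delta_1$, and three near a general point of $\Delta_2$. The three sheets are
distinct by Step 1, and the monodromy along each sheet is a transvection.

Both $\Delta_1$ and $\Delta_2$ have class 4. So at least $4+3\cdot4=16$ simple tangents to these sheets pass through a general
point of $P$. On each of them, $h^1$ of $\IC(\VV)$ drops by 1. By Lemma \ref{radon}, the corresponding $g_p$ fixes a hyperplane
of $W$, that is, it is a reflection. By (\ref{16}), there are no other branch points. Thus $B$ has degree 16, and $G$ is an
irreducible Weyl group of rank 6.

{\em Step 5: the type.} Take $w$ as in Section 4, and let $S$ be a resolution of $Y/G_w$. In type $A_6$, the Hurwitz formula
gives $K_S\cdot H=16-21$. In types $B_6$ and $D_6$, it gives $K_S\cdot H\leq32-36$. Both contradict (\ref{KH}). So the type
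is $E_6$.

The family of smooth loci is topologically trivial, and a quasi-\'etale cover of $X_0$ has connected fibers over $P$.
So the same holds for $X$, and $X$ is irreducible symplectic as in the proof of Theorem \ref{construction}.
\end{proof}

\begin{remark}\label{notclassical}
{\em Comparison with the classical systems.} By Theorem \ref{converse}, the pair $(G,W)$ is an isogeny invariant. For the Jacobian
system of a net of curves on a surface, $G$ lies in the symmetric group on $r+1$ letters. For the Prym system of a double cover,
$G$ acts on $W$ by signed permutations. The Weyl groups of $G_2$ and $E_6$ have orders 12 and 51840, which are too large for either.
In particular, $(1,3)$-polarized Lagrangian fibrations are not confined to the generalized Kummer type.
\end{remark}

\begin{remark}
{\em Smaller Betti numbers.} The equations of Proposition \ref{numerics} have further solutions with $b_2\leq6$. One has type $F_4$,
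with $D=6+6$, $n_4=16$ and $b_2=6$. Another has type $E_7$, with $D=18$ and $b_2=5$. We do not know whether they are realized.
Type $E_8$ never occurs, by (\ref{noether}) and the inequality $b\geq2$.
\end{remark}

\end{document}
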